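\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bE}{\mathbf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\dist}{dist}

\title{Exponential decay of correlations for the Ising model\\ in a marginally correlated random field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Ising model on $\Z^d$, $d\geq 3$, in a stationary Gaussian external field whose correlations decay like $|x|^{-2}$ or more slowly. The exponent $2$ is the borderline of the Imry--Ma argument, and it is attained by the Gaussian free field on $\Z^4$. We prove that boundary influence decays exponentially, at every temperature and however weak the field.
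\end{abstract}

\section{Introduction}

Fix $d\geq 3$. Let $\{\mathsf h_x: x\in\Z^d\}$ be a centered stationary Gaussian field whose spectral density $\varrho$ satisfies
\begin{equation}\label{eq-spectral}
\varrho(k)\geq \epsilon^2|k|^{2-d}\quad\mbox{for } k\in[-\pi,\pi]^d.
\end{equation}
No upper bound on $\varrho$ is assumed. Let $b:\Z^d\to\mathbb R$ be deterministic and put $h=b+\mathsf h$. For a finite set $\Lambda\subset\Z^d$, the Hamiltonian with plus or minus boundary condition is
\begin{equation}\label{eq-H}
H^{\Lambda,\pm}(\sigma)=-\sum_{x\sim y,\ \{x,y\}\cap\Lambda\neq\emptyset}\sigma_x\sigma_y-\sum_{x\in\Lambda}h_x\sigma_x,\qquad \sigma\equiv\pm1\mbox{ on }\Lambda^c,
\end{equation}
where each edge is counted once. At temperature $T=1/\beta$, we write $\langle\cdot\rangle^{\Lambda,\pm}$ for expectation under the measure proportional to $e^{-\beta H^{\Lambda,\pm}}$. At $T=0$ this means evaluation at the almost surely unique minimizer. We write $\E$ for the average over the field, $o$ for the origin, and $\Lambda_L=\{x:|x|_\infty\leq L\}$.

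\begin{theorem}\label{thm-main}
There is $C=C(d)$ such that, if \eqref{eq-spectral} holds with $0<\epsilon\leq 1/2$, then for all $b$, all $T\in[0,\infty)$ and all $L\geq1$,
$$\E\big(\langle\sigma_o\rangle^{\Lambda_L,+}-\langle\sigma_o\rangle^{\Lambda_L,-}\big)\leq Ce^{-L/\xi},\qquad\mbox{where }\xi=\exp\big(C\epsilon^{-4}\log(1/\epsilon)\big).$$
\end{theorem}

The theorem covers every nonzero multiple of the Gaussian free field on $\Z^3$ or $\Z^4$, for which $\varrho\asymp|k|^{-2}$. In every $d\geq3$ it also covers the covariances proportional to $(1+|x|^2)^{-\gamma/2}$ with $0<\gamma\leq2$. Indeed, writing such a covariance as a mixture of the functions $e^{-s|x|^2}$ and applying Poisson summation gives $\varrho(k)\geq c|k|^{\gamma-d}$.

The exponent in \eqref{eq-spectral} comes from the argument of Imry and Ma \cite{IM}. If the covariance decays like $|x|^{-\gamma}$ with $\gamma<d$, then the sum of the field over a box of side $R$ has size $R^{d-\gamma/2}$, while reversing the box costs $R^{d-1}$. Weak disorder should therefore preserve order for $\gamma>2$ and destroy it for $\gamma<2$; see \cite[Section 2.2]{Nat} for a review of correlated fields. At $\gamma=2$ the two quantities are comparable on every scale. The heuristic then does not say whether the correlation length is finite, or whether there is a phase with power-law decay. Exact ground-state computations in three dimensions \cite{AH} were reported to be compatible with a transition at infinitesimal disorder only for $\gamma=1$. Theorem~\ref{thm-main} shows that the correlation length is finite for all $\gamma\leq2$, including the borderline.

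The corresponding borderline for independent fields is $d=2$. There Aizenman and Wehr \cite{AW} proved that boundary influence tends to zero. Rates were obtained in \cite{Cha,AP}, and exponential decay was proved by Ding and Xia \cite{DX} and by Aizenman, Harel and Peled \cite{AHP}. For $d\geq3$, a weak independent field preserves order at low temperature \cite{Imb,BK,DZ}. In these dimensions exponential decay is known for strong independent fields (see \cite{CJN} and \cite[Appendix A]{AP}), and for arbitrary fields above the critical temperature of the pure model \cite{DSS}. We know of no earlier proof of exponential decay for a weak correlated field at low temperature in any dimension $d\geq3$. We do not treat $\gamma>2$, and we do not expect our bound on $\xi$ to be sharp.

Both planar proofs show that paths of disagreement are tortuous, by combining planar topology with a theorem of Aizenman and Burchard \cite{AB}. That route is not available here. We work instead with the flows dual to the minimum cut description of ground states \cite{PR}. Suppose that a sizeable part of the disagreement set survives a shift of the field on scale $r$. Then the flow must carry the added field away, which costs it energy on scale $r$. The total energy is bounded, so this cannot happen on many scales. At positive temperature we realize the Gibbs measure as a ground state among non-anticipating configurations, and the same argument applies.

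Several ingredients are due to others. The surface tension estimate in Lemma~\ref{lem-tension} is that of \cite{AW,AP}. The set of disagreements common to a field and its shift was introduced in \cite{DX}, and Lemma~\ref{lem-two-fields} is a relative of the perturbation lemma there. The finite-size criterion is the one of \cite[Appendix A]{AP} and \cite[Proposition 6.2]{AHP}. Looking for a scale on which a monotone energy is nearly constant is a familiar device in homogenization \cite{AS}, and multi-scale gains in the planar model appear in \cite{DW}. Lemma~\ref{lem-logit} is the dynamic logit formula of discrete choice theory \cite{Rust}. We include proofs of all of these in the form we need.

Section~\ref{sec-zero} proves Theorem~\ref{thm-main} for $T=0$, and Section~\ref{sec-positive} treats $T>0$. Throughout, $c$ and $C$ are positive constants depending only on $d$, and distances on $\Z^d$ are $\ell^\infty$ distances.

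\section{Exponential decay at zero temperature}\label{sec-zero}

\subsection{Outline of the proof}\label{sec-outline}

We identify a configuration with its set $S\subset\Z^d$ of plus spins, and write $h(A)=\sum_{x\in A}h_x$. Up to an additive constant, half of the Hamiltonian in $\Lambda$ is
$$e(S)=\#\{\mbox{edges meeting $\Lambda$ with exactly one endpoint in $S$}\}-h(S\cap\Lambda).$$
This formula makes sense for every boundary condition $S\setminus\Lambda$, and
\begin{equation}\label{eq-submodular}
e(S\cap S')+e(S\cup S')\leq e(S)+e(S').
\end{equation}
Let $S^{\Lambda,\pm}$ be the minimizers with plus and minus boundary conditions, and let $G^{\Lambda,\pm}$ be the minimal values. It is a standard consequence of \eqref{eq-submodular} that minimizers increase with the boundary condition and with the field. Define
$$D^\Lambda=S^{\Lambda,+}\setminus S^{\Lambda,-},\qquad p_x^\Lambda=\tfrac12\big(\langle\sigma_x\rangle^{\Lambda,+}-\langle\sigma_x\rangle^{\Lambda,-}\big),\qquad \Delta^\Lambda=G^{\Lambda,-}-G^{\Lambda,+}.$$
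Note that $D^\Lambda\supset\Lambda^c$ and $p_x^\Lambda=\one\{x\in D^\Lambda\}$. The quantity $p_x^\Lambda$ decreases as $\Lambda$ grows. Moreover $\Delta^\Lambda$ is a Lipschitz function of $h$, and almost everywhere
\begin{equation}\label{eq-derivative}
\partial\Delta^\Lambda/\partial h_x=p_x^\Lambda\geq0\qquad(x\in\Lambda).
\end{equation}

We first extract from the field one independent variable for each dyadic cube. This is an elementary one-sided version of a finite range decomposition; compare \cite{Bau}. Let $\cD_n$ be the partition of $\Z^d$ into dyadic cubes of side $2^n$. For a cube $B$ of side $r$, let $B^s=\{x:\dist(x,B)\leq sr\}$.

\begin{lemma}\label{lem-decomposition}
There are functions $\varphi_B$ with $c\one_B\leq\varphi_B\leq\one_{B^d}$, and a number $a=c\epsilon\leq1/2$, such that for every $N$ the field $h$ is a mixture, over deterministic $b'$, of the fields
\begin{equation}\label{eq-field}
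b'+a\sum_{n=0}^N\sum_{B\in\cD_n}2^{-n}g_B\varphi_B.
\end{equation}
Here the $g_B$ are independent standard Gaussians. The functions $\varphi_B$ of a given level are translates of each other, and $\varphi_B=\one_B$ at level $0$.
\end{lemma}
\begin{proof}
Put $\psi_1=\one_{\{o\}}$. For $r=2^n\geq2$, let $\psi_r$ be the $d$-fold convolution of the uniform probability measure on $\Lambda_r$. Then $\psi_r$ is supported in $\Lambda_{dr}$, it is at least $cr^{-d}$ on $\Lambda_r$, and $|\hat\psi_r(k)|\leq C(1+r|k|)^{-d}$.

Let $w_n$ be independent white noises on $\Z^d$ and put $h_n=r^{d/2-1}\psi_r*w_n$. Since $d\geq3$, the spectral densities of the $h_n$ have sum at most
$$C\sum_{n\geq0}2^{n(d-2)}(1+2^n|k|)^{-2d}\leq C|k|^{2-d}.$$
By \eqref{eq-spectral}, for $a=c\epsilon$ the field $\mathsf h$ has the law of $a\sum_{n\leq N}h_n$ plus an independent Gaussian field. For $B\in\cD_n$ put $g_B=r^{-d/2}\sum_{x\in B}w_n(x)$ and $\varphi_B=\psi_r*\one_B$. Then $h_n$ is the sum of $r^{-1}\sum_Bg_B\varphi_B$ and an independent field. We condition on everything except the $g_B$.
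\end{proof}

From now on $h$ denotes a field of the form \eqref{eq-field}, which we call a field of level $N$. Conditioning on the variables of the higher levels turns it into a field of any lower level. The variables of level $0$ make all minimizers almost surely unique. For $Q\in\cD_N$ put $\Lambda(Q)=Q^{d+5}$ and
$$M_N=\sup_{b'}\E\sum_{x\in Q}p_x^{\Lambda(Q)},$$
where the field has level $N$. This does not depend on $Q$, and $M_N\leq2^{dN}$. It will be enough to make $M_N$ smaller than a dimensional constant.

Fix $Q\in\cD_N$ and let $R=2^N$. We use the inner cube $I=Q^d$ and three nested annuli,
$$\cA=Q^{d+5}\setminus Q^d,\qquad \cA'=Q^{d+4}\setminus Q^{d+1},\qquad \cA''=Q^{d+3}\setminus Q^{d+2}.$$
Let $G^{s,s'}$ be the minimal value of $e$ in $\cA$ with boundary condition $s$ on $I$ and $s'$ on $\Lambda(Q)^c$. Define the surface tension and the volume of disagreement by
$$\tau=G^{+,-}+G^{-,+}-G^{+,+}-G^{-,-},\qquad V=\sum_{x\in\cA'}p_x^{\cA}.$$
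Let $j$ be the least integer with $2^j\geq d+5$.

\begin{lemma}\label{lem-tension}
For $N\geq j$ and every field of level $N$,
$$\E\sum_{x\in Q}p_x^{\Lambda(Q)}\leq \frac{CR}{a}\,\E\tau\qquad\mbox{and}\qquad \E V\leq CM_{N-j}.$$
\end{lemma}
\begin{proof}
By \eqref{eq-derivative}, $\Delta^{\Lambda(Q)}$ is nondecreasing in each $h_x$. Sending the field on $I$ to $-\infty$ and to $+\infty$ shows that $\Delta^{\Lambda(Q)}$ lies between $G^{-,-}-G^{-,+}$ and $G^{+,-}-G^{+,+}$. This interval has length $\tau$, and it does not depend on $g_Q$ because $\varphi_Q$ is supported in $I$. The derivative of $\Delta^{\Lambda(Q)}$ in $g_Q$ is at least $caR^{-1}\sum_{x\in Q}p_x^{\Lambda(Q)}$. Integrating in $g_Q$, whose density is at most $1$, gives the first bound.

The annulus $\cA'$ is a union of at most $C$ cubes $Q'\in\cD_{N-j}$, each with $\Lambda(Q')\subset\cA$. Since $p^\cA_x\leq p_x^{\Lambda(Q')}$, the second bound follows.
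\end{proof}

Cutting along a square shell gives $\tau\leq CV/R$, and hence $M_N\leq Ca^{-1}M_{N-j}$. This is of no use when $a$ is small. Our main estimate says that the constant in the bound on $\tau$ can be made arbitrarily small.

\begin{prop}\label{prop-key}
Let $0<t\leq1$, let $K\geq d$ be a power of $2$, and suppose that $R\geq K^{2K}$. For every field of level $N$,
$$\E\tau\leq\frac CR\Big(at+\frac1{at\sqrt K}\Big)\E V.$$
\end{prop}

The proof has three steps.
\begin{itemize}
\item In Section~\ref{sec-flows} we describe the disagreement set in $\cA$ by flows.
\item In Section~\ref{sec-perturbation} we shift the field by about $at/r$ near a cube of side $r$. The disagreements destroyed by the shift are cheap to cut around. Hence $\tau$ is controlled by those that survive.
\item In Section~\ref{sec-increment} we find a scale $r$ at which few disagreements survive.
\end{itemize}

\subsection{Flows on the disagreement set}\label{sec-flows}

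Until the end of Section~\ref{sec-increment} the domain is $\cA$, and we write $S^\pm$, $D$ and $\Delta$ without the superscript. Thus $V=|D\cap\cA'|$. We consider only edges meeting $\cA$. Such an edge is \emph{free} if both its endpoints lie in $D$. For $X\subset D$, let $\partial X$ be the set of oriented free edges $(x,y)$ with $x\in X$ and $y\notin X$.

A \emph{flow} for $h$ is an antisymmetric function $\theta$ on oriented edges, with $|\theta|\leq1$, which vanishes on edges not meeting $D$ and satisfies
\begin{equation}\label{eq-saturation}
\theta(x,y)=1\ \mbox{ if }x\in D,\ y\notin S^+,\qquad \theta(x,y)=-1\ \mbox{ if }x\in D,\ y\in S^-.
\end{equation}
So $\theta$ may be chosen freely exactly on the free edges. Put $\dv\theta(x)=\sum_{y\sim x}\theta(x,y)$. We call $\theta$ \emph{exact} if $\dv\theta=h$ on $D\cap\cA$.

Let $\theta$ be any flow, and let $X\subset D$ be such that $X\setminus\cA$ is $\emptyset$ or $I$. Then
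\begin{align}
e(S^-\cup X)-e(S^-)&=\sum_{\partial X}(1-\theta)+\kappa_\theta(X),\label{eq-up}\\
e(S^+\setminus X)-e(S^+)&=\sum_{\partial X}(1+\theta)-\kappa_\theta(X),\label{eq-down}
\end{align}
where
$$\kappa_\theta(X)=\sum_{x\in X\cap\cA}\big(\dv\theta(x)-h_x\big)+\sum_{x\in X\setminus\cA}\ \sum_{y\in\cA,\,y\sim x}\theta(x,y).$$
To check this, let $n_+$ and $n_-$ be the numbers of edges from $X$ to $(S^+)^c$ and from $X$ to $S^-$. The left sides of \eqref{eq-up} and \eqref{eq-down} are $|\partial X|\pm(n_+-n_--h(X\cap\cA))$. On the other hand, $\kappa_\theta(X)+h(X\cap\cA)$ is the total flow out of $X$, which equals $\sum_{\partial X}\theta+n_+-n_-$ by \eqref{eq-saturation}.

\begin{lemma}\label{lem-exact}
An exact flow exists.
\end{lemma}
\begin{proof}
The restrictions of $\dv\theta$ to $D\cap\cA$ form a compact convex set. If it does not contain $h$, there is a function $w$ supported on $D\cap\cA$ with $\sum_xw_x(\dv\theta(x)-h_x)<0$ for every flow $\theta$.

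Take $\theta(x,y)=\operatorname{sign}(w_x-w_y)$ on free edges, and let $s>0$. For $X=\{w>s\}$ we have $\theta=1$ on $\partial X$, so \eqref{eq-up} and the minimality of $S^-$ give $\sum_X(\dv\theta-h)\geq0$. For $X=\{w<-s\}$, \eqref{eq-down} gives $\sum_X(\dv\theta-h)\leq0$ in the same way. Integrating over $s$ yields $\sum_xw_x(\dv\theta(x)-h_x)\geq0$, a contradiction.
\end{proof}

\subsection{A perturbative analysis}\label{sec-perturbation}

We now compare two ordered fields. Objects associated with the larger field carry a prime.

\begin{lemma}\label{lem-two-fields}
Let $h\leq h'$ and $U=D\cap D'$.

(a) We have
$$\big[e(S^-\cup(D\setminus U))-e(S^-)\big]+\big[e'(S'^+\setminus(D'\setminus U))-e'(S'^+)\big]\leq\Delta'-\Delta,$$
and both brackets are nonnegative.

(b) Let $\theta$ and $\theta'$ be flows for $h$ and $h'$. Let $\zeta=\theta'-\theta$ on edges with both endpoints in $U$, and $\zeta=0$ on all other edges. Then $\dv\zeta\geq\dv\theta'-\dv\theta$ on $U\cap\cA$.
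\end{lemma}
\begin{proof}
By monotonicity, $U=S^+\setminus S'^-$. The two modified configurations in (a) are $S^+\cap S'^-$ and $S^+\cup S'^-$, so the brackets are nonnegative by minimality. Since $h'\geq h$,
$$e'(S^+\cup S'^-)-e'(S'^-)\leq e(S^+\cup S'^-)-e(S'^-)\leq e(S^+)-e(S^+\cap S'^-),$$
where the second inequality is \eqref{eq-submodular}. Rearranging gives (a).

For (b), let $x\in U\cap\cA$ and let $y\notin U$ be a neighbor of $x$. Either $y\notin S^+$, and then $\theta(x,y)=1$, or $y\in S'^-$, and then $\theta'(x,y)=-1$. In both cases $\theta'(x,y)-\theta(x,y)\leq0$. Discarding these edges therefore increases the divergence at $x$.
\end{proof}

Fix a dyadic scale $r\leq R/d$, and let $\cB$ be the set of dyadic cubes of side $r$ in $\cA''$. Then $B^d\subset\cA'$ for each $B\in\cB$.

For each $B\in\cB$ we define a field $h^B$ by performing one Metropolis step on $g_B$. Let $\nu$ be the standard Gaussian density. We propose $g'=g_B\pm t$ with a fair sign, and accept with probability $\min(1,\nu(g')/\nu(g_B))$. The auxiliary randomness is independent for different cubes, and $\E$ includes it. Let $\mathcal M_B$ be the event of acceptance. Then
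\begin{equation}\label{eq-shift}
h^B=h\pm\frac{at}{r}\varphi_B\ \mbox{ on }\mathcal M_B,\qquad h^B=h\ \mbox{ otherwise},
\end{equation}
and the pair $(h,h^B)$ is exchangeable. Put
$$U_B=D(h)\cap D(h^B),\qquad P_r=\sum_{B\in\cB}\E\big[\,|U_B\cap B|\,\one_{\mathcal M_B}\big].$$
Thus $P_r$ measures the disagreements that survive the shifts.

\begin{lemma}\label{lem-cut}
We have $\E\tau\leq CR^{-1}(at\,\E V+P_r)$.
\end{lemma}
\begin{proof}
Let $\hat h^B$ be obtained from $h$ by moving $g_B$ a distance $t$ in the direction of the origin. Put
$$\hat U_B=D\cap D(\hat h^B),\qquad A_B=D\setminus\hat U_B,\qquad \delta_B=|\Delta(\hat h^B)-\Delta(h)|.$$
Note that $A_B\subset\cA$. Call $B$ \emph{raised} if $\hat h^B\geq h$, and \emph{lowered} otherwise. Fix an exact flow $\theta$ for $h$. Lemma~\ref{lem-two-fields}(a), together with \eqref{eq-up} and \eqref{eq-down}, gives
\begin{equation}\label{eq-cheap}
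\sum_{\partial A_B}(1-\theta)\leq\delta_B\ \mbox{ if $B$ is raised},\qquad\sum_{\partial A_B}(1+\theta)\leq\delta_B\ \mbox{ if $B$ is lowered}.
\end{equation}

The annulus $\cA''$ is a union of $R/r$ concentric square shells of thickness $r$, each tiled by cubes of $\cB$. Fix one shell, and one of the $r$ values that $\dist(\cdot,Q)$ takes on it, say $\rho$. Let $W$ be the union of the $A_B$ over the raised cubes of the shell, and let $W'$ be the union over its lowered cubes. Put
$$Y=\{x\in D:\dist(x,Q)\leq\rho\},\qquad X=(Y\cup W)\setminus W',\qquad X'=(Y\setminus W)\cup W'.$$
We have $X\setminus\cA=X'\setminus\cA=I$, so $\kappa_\theta(X)=\kappa_\theta(X')$. The sets $S^-\cup X$ and $S^+\setminus X'$ are competitors for $G^{+,-}$ and $G^{-,+}$. Hence \eqref{eq-up} and \eqref{eq-down} give
\begin{equation}\label{eq-two-cuts}
\tau\leq\sum_{\partial X}(1-\theta)+\sum_{\partial X'}(1+\theta).
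\end{equation}

An edge of $\partial X$ enters $W'$, or leaves $W$, or starts at a point of $Y\setminus(W\cup W')$ and leaves $Y$. An edge of $\partial X'$ leaves $W'$, or enters $W$, or is of the same third kind. By antisymmetry, each edge of the first two kinds contributes to \eqref{eq-two-cuts} one of the nonnegative terms in \eqref{eq-cheap}. An edge of the third kind contributes at most $2$. It starts at distance exactly $\rho$ from $Q$, at a point of $\hat U_B\cap B$ for some cube $B$ of the shell. Averaging over $\rho$ and over the shells, we obtain
\begin{equation}\label{eq-averaged}
\tau\leq\frac rR\sum_{B\in\cB}\Big(2\delta_B+\frac{8d}r|\hat U_B\cap B|\Big).
\end{equation}

Given $h$ and the variables $g$, the Metropolis step is accepted and produces $\hat h^B$ with probability at least $\frac12e^{-t^2/2}\geq\frac14$. Therefore $\sum_B\E|\hat U_B\cap B|\leq4P_r$ and $\E\delta_B\leq4\E|\Delta(h^B)-\Delta(h)|$.

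It remains to bound the last expectation. Fix all the variables except $g_B$, and regard $\Delta$ and $p_x$ as functions of $g=g_B$. By \eqref{eq-derivative}, the conditional expectation of $|\Delta(h^B)-\Delta(h)|$ equals
$$\int_{\mathbb R}\min\big(\nu(g),\nu(g+t)\big)\int_0^t\frac ar\sum_x\varphi_B(x)\,p_x(g+u)\,du\,dg.$$
Since $\min(\nu(g),\nu(g+t))\leq\nu(g+u)$ for $0\leq u\leq t$, we get
$$\E|\Delta(h^B)-\Delta(h)|\leq\frac{at}r\,\E|D\cap B^d|.$$
The sets $B^d$ lie in $\cA'$ and have bounded overlap. Substituting into \eqref{eq-averaged} proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-key}}\label{sec-increment}

For a flow $\theta$, let $\mathcal E(\theta)$ be the sum of $\theta^2$ over the free edges meeting $\cA'$, and let
$$\err(\theta)=\sum_{x\in D\cap\cA'}|\dv\theta(x)-h_x|,\qquad\Psi_\lambda=\min_\theta\big\{\mathcal E(\theta)+\lambda\err(\theta)\big\}.$$
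The parameter $\lambda>0$ plays the role of a length. The function $\Psi_\lambda$ is nondecreasing in $\lambda$, and testing with an exact flow shows that
\begin{equation}\label{eq-budget}
0\leq\Psi_\lambda\leq2dV.
\end{equation}
By strict convexity the minimizer is unique on the free edges meeting $\cA'$. We set it to zero on the other free edges, which makes it a measurable function of $h$.

\begin{lemma}\label{lem-increment}
For every dyadic $r\leq R/d$ and every $K\geq1$,
$$at\,P_r\leq C\Big(\E V\cdot\big(\E\Psi_{Kr}-\E\Psi_{r/K}+K^{-1}\E V\big)\Big)^{1/2}.$$
\end{lemma}
\begin{proof}
Let $\theta$ and $\theta_B$ be the minimizers for $\lambda=Kr$ in the fields $h$ and $h^B$. Let $\zeta_B=\theta_B-\theta$ on edges with both endpoints in $U_B$, and $\zeta_B=0$ elsewhere. Put $\chi_B(x)=(1-\dist(x,B)/r)_+$, and for an edge $f=\{x,y\}$ put $\chi_B(f)=(\chi_B(x)+\chi_B(y))/2$. Edges with $\chi_B(f)>0$ lie in $B^1$. Define
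$$\eta_B(x)=\one_{U_B}(x)\big(|\dv\theta(x)-h_x|+|\dv\theta_B(x)-h^B_x|\big),\qquad E_B=\sum_{x\in B^1}\eta_B(x).$$
By exchangeability, the two terms in $\eta_B$ have the same expectation. By \eqref{eq-budget}, $\err(\theta)\leq2dV/(Kr)$. Consequently
\begin{equation}\label{eq-errors}
\E\err(\theta)+\sum_{B\in\cB}\E E_B\leq\frac{C\,\E V}{Kr}.
\end{equation}
We bound the quantity
$$Z=\sum_{B\in\cB}\E\sum_f\chi_B(f)\zeta_B(f)^2$$
from below and from above.

\medskip\noindent{\bf Step 1: surviving disagreements force the flow to change.}
On $\mathcal M_B$, let $s_B$ be the sign in \eqref{eq-shift}. Lemma~\ref{lem-two-fields}(b) gives
\begin{equation}\label{eq-sign}
s_B\dv\zeta_B\geq\frac{at}r\varphi_B\one_{U_B}-\eta_B\quad\mbox{on }B^1.
\end{equation}
(Off $U_B$ both sides vanish.) We multiply by $\chi_B^2$ and sum by parts, using $|\chi_B(x)^2-\chi_B(y)^2|\leq2\chi_B(f)/r$ for $f=\{x,y\}$. This gives
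$$c\,at\,|U_B\cap B|\,\one_{\mathcal M_B}\leq2\sum_f\chi_B(f)|\zeta_B(f)|+rE_B.$$
At most $2d|D\cap B^1|$ edges contribute to the sum on the right. Summing over $B$ and applying Cauchy--Schwarz and \eqref{eq-errors}, we obtain
\begin{equation}\label{eq-lower}
at\,P_r\leq C(Z\,\E V)^{1/2}+CK^{-1}\E V.
\end{equation}

\medskip\noindent{\bf Step 2: the change can be localized.}
We claim that
\begin{equation}\label{eq-local}
\sum_x|\dv(\chi_B\zeta_B)(x)|\leq\frac Cr|D\cap B^1|+2E_B.
\end{equation}
Off $\mathcal M_B$ we have $\zeta_B=0$. On $\mathcal M_B$, inequality \eqref{eq-sign} implies $|\dv\zeta_B|\leq s_B\dv\zeta_B+2\eta_B$ on $B^1$. Multiply by $\chi_B$ and sum by parts. Since $|\zeta_B|\leq2$ and $\chi_B$ is $1/r$-Lipschitz,
$$\sum_x\chi_B(x)|\dv\zeta_B(x)|\leq\frac Cr|D\cap B^1|+2E_B.$$
The same two facts bound the $\ell^1$ norm of $\dv(\chi_B\zeta_B)-\chi_B\dv\zeta_B$ by $C|D\cap B^1|/r$. This proves \eqref{eq-local}.

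\medskip\noindent{\bf Step 3: averaging the flows lowers the energy.}
Let $\alpha=3^{-d}/2$, so that $\alpha\sum_B\chi_B\leq1/2$, and set
$$\tilde\theta=\theta+\alpha\sum_{B\in\cB}\chi_B\zeta_B.$$
This differs from $\theta$ only on free edges, where it is a convex combination of numbers in $[-1,1]$. So $\tilde\theta$ is a flow for $h$.

If $q_i\geq0$ and $\sum_iq_i\leq1/2$, then Cauchy--Schwarz gives
$$\Big(u+\sum_iq_i(u_i-u)\Big)^2\leq u^2+\sum_iq_i(u_i^2-u^2)-\frac12\sum_iq_i(u_i-u)^2.$$
Applying this on each edge, we find
$$\mathcal E(\tilde\theta)\leq\mathcal E(\theta)+\alpha\sum_B\sum_{f\subset U_B}\chi_B(f)\big(\theta_B(f)^2-\theta(f)^2\big)-\frac\alpha2\sum_B\sum_f\chi_B(f)\zeta_B(f)^2.$$
For each $B$, the middle term changes sign when $h$ and $h^B$ are exchanged, so its expectation is zero. Since $\mathcal E(\theta)\leq\Psi_{Kr}$, it follows that $\E\mathcal E(\tilde\theta)\leq\E\Psi_{Kr}-\alpha Z/2$.

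By \eqref{eq-errors} and \eqref{eq-local}, $\E\err(\tilde\theta)\leq C\,\E V/r$. Using $\tilde\theta$ as a competitor for $\lambda=r/K$, we conclude that
$$\E\Psi_{r/K}\leq\E\Psi_{Kr}-\frac\alpha2Z+CK^{-1}\E V.$$
Together with \eqref{eq-lower}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-key}]
Consider the scales $r=K^{2i+1}$ for $0\leq i<K$. They are dyadic and at most $R/d$. The corresponding differences $\E\Psi_{Kr}-\E\Psi_{r/K}$ telescope, so by \eqref{eq-budget} one of them is at most $2d\,\E V/K$. For this $r$, Lemma~\ref{lem-increment} gives $P_r\leq C\,\E V/(at\sqrt K)$. Now apply Lemma~\ref{lem-cut}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-main} for $T=0$}\label{sec-conclusion}

Lemma~\ref{lem-tension} and Proposition~\ref{prop-key} give, for $2^N\geq K^{2K}$,
$$M_N\leq C\Big(t+\frac1{a^2t\sqrt K}\Big)M_{N-j}.$$
Choose $t=t(d)$ small, and then choose a power of two $K\leq Ca^{-4}$ large enough that $M_N\leq M_{N-j}/2$ for all $N\geq N_0:=2K\log_2K$. Let $m_0=m_0(d)>0$ be a constant, fixed below. Since $M_{N_0}\leq2^{dN_0}$, there is $N\leq CN_0$ with $M_N\leq m_0$. Fix this $N$, so that
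$$R=2^N\leq\exp\big(C\epsilon^{-4}\log(1/\epsilon)\big).$$
By Lemma~\ref{lem-decomposition}, it suffices to prove $\E p_o^{\Lambda_L}\leq Ce^{-cL/R}$ for every field of level $N$. We may assume that $L\geq CR$.

Every site of $D^{\Lambda_L}$ is joined to $\Lambda_L^c$ within $D^{\Lambda_L}$. Indeed, suppose that $A\subset\Lambda_L$ is a connected component of $D^{\Lambda_L}$. Adding $A$ to $S^{\Lambda_L,-}$ and removing it from $S^{\Lambda_L,+}$ change the energy by opposite amounts. Both changes are nonnegative, so both vanish, which contradicts uniqueness.

Suppose that $o\in D^{\Lambda_L}$, and put $k=\lfloor L/(2R)\rfloor$. Then there is a self-avoiding sequence of $k$ face-adjacent cubes of $\cD_N$, starting with the cube of $o$, each of which meets $D^{\Lambda_L}$. There are at most $(2d)^k$ possible sequences, and all their cubes satisfy $\Lambda(Q)\subset\Lambda_L$. From each sequence select, by a fixed rule, cubes $Q_1,\dots,Q_l$ at mutual distances at least $10dR$, with $l\geq ck$. By monotonicity, the indicator that all of them meet $D^{\Lambda_L}$ is at most
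\begin{equation}\label{eq-product}
\prod_{i=1}^l\sum_{x\in Q_i}p_x^{\Lambda(Q_i)}.
\end{equation}
No function $\varphi_B$ of level at most $N$ has support meeting two of the sets $\Lambda(Q_i)$. The factors in \eqref{eq-product} are therefore independent, and
$$\E p_o^{\Lambda_L}\leq(2d)^km_0^{ck}\leq e^{-k}$$
if $m_0$ is small enough. \qed

\section{Exponential decay at positive temperatures}\label{sec-positive}

Fix $\beta\in(0,\infty)$. In this section each minimal value $G$ is replaced by the free energy
$$G=-\frac1{2\beta}\log\sum_Se^{-2\beta e(S)},$$
where the sum is over the sets $S$ with the given boundary condition. The quantities $\Delta^\Lambda$, $p_x^\Lambda$, $M_N$, $\tau$ and $V$ are defined by the same formulas as before. Identity \eqref{eq-derivative} and the monotonicity of $p^\Lambda_x$ in $\Lambda$ remain true. So Lemma~\ref{lem-tension} holds, with the same proof. Two things remain to be proved: Proposition~\ref{prop-key}, and the bound \eqref{eq-product} in the final percolation argument.

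\subsection{The Gibbs measure as a non-anticipating ground state}

Enumerate $\cA$ as $x_1,\dots,x_m$. Let $\{\ell_x:x\in\cA\}$ be independent of each other and of everything else, with
$$\mathbf P(\ell_x\leq u)=(1+e^{-2\beta u})^{-1}.$$
We write $\mathbf P$ and $\bE$ for probability and expectation with respect to $\ell$ alone. Let $\cF_{x_i}$ be the $\sigma$-field generated by $\ell_{x_1},\dots,\ell_{x_i}$. A random set $S$ is \emph{adapted} if $S\setminus\cA$ is deterministic and $\{x\in S\}\in\cF_x$ for each $x\in\cA$. For such a set put
$$\bar e(S)=\bE\big[e(S)-\ell(S\cap\cA)\big].$$

\begin{lemma}\label{lem-logit}
For each field and each boundary condition, the minimum of $\bar e$ over adapted sets equals the free energy $G$. The minimizer is unique up to null sets, and its law is the Gibbs measure.
\end{lemma}
\begin{proof}
Given an adapted $S$, let $G_i$ be the free energy with the spins at $x_1,\dots,x_i$ frozen as in $S$. Then $G_0=G$ and $G_m=e(S)$. Given the first $i-1$ spins, let $G_i^{\rm in}$ and $G_i^{\rm out}$ be the two possible values of $G_i$. We have $\bE(\ell_x+u)_+=(2\beta)^{-1}\log(1+e^{2\beta u})$ for every $u$. Writing $\bE_{i-1}$ for conditional expectation given the first $i-1$ of the $\ell_x$, we deduce
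$$G_{i-1}=\bE_{i-1}\min\big(G_i^{\rm out},\,G_i^{\rm in}-\ell_{x_i}\big)\leq\bE_{i-1}\big[G_i-\ell_{x_i}\one\{x_i\in S\}\big].$$
Summing over $i$ gives $G\leq\bar e(S)$. Equality holds if and only if, almost surely and for every $i$, the site $x_i$ belongs to $S$ exactly when $\ell_{x_i}>G_i^{\rm in}-G_i^{\rm out}$. This rule determines $S$. It includes $x_i$ with conditional probability $(1+e^{2\beta(G_i^{\rm in}-G_i^{\rm out})})^{-1}$, which is the conditional Gibbs probability.
\end{proof}

Adapted sets are closed under unions and intersections, and $\bar e$ satisfies \eqref{eq-submodular}. By uniqueness, the minimizers therefore increase with the boundary condition and with the field. Let $S^\pm$ be the minimizers for plus and minus boundary conditions, and let $D=S^+\setminus S^-$. Then
$$p_x^\cA=\mathbf P(x\in D),\qquad V=\bE|D\cap\cA'|.$$
We use the same variables $\ell$ for all fields.

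\subsection{Proof of Proposition~\ref{prop-key} for $T>0$}

A flow is now a measurable function of $\ell$ which almost surely satisfies the conditions of Section~\ref{sec-flows}. It need not be adapted. Define
$$\Dv\theta(x)=\bE[\dv\theta(x)\mid\cF_x],$$
and call $\theta$ exact if $\Dv\theta(x)=h_x+\ell_x$ almost surely on $\{x\in D\}$, for each $x\in\cA$. If $w_x$ is square integrable and $\cF_x$-measurable, then
\begin{equation}\label{eq-tower}
\bE[w_x\dv\theta(x)]=\bE[w_x\Dv\theta(x)].
\end{equation}

We read Sections~\ref{sec-flows}--\ref{sec-increment} with the following substitutions. Sets are adapted, $e$ becomes $\bar e$, and $\dv\theta-h$ becomes $\Dv\theta-h-\ell$. Every cardinality, and every sum over sites or edges, is averaged under $\bE$. We verify the steps in order.

\medskip\noindent\emph{Identities \eqref{eq-up} and \eqref{eq-down}.}
Their derivation was purely algebraic, so they hold for each value of $\ell$, with $h+\ell$ in place of $h$. For adapted $X$, take expectations and apply \eqref{eq-tower} with $w_x=\one\{x\in X\}$.

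\medskip\noindent\emph{Lemma~\ref{lem-exact}.}
The flows form a bounded, closed, convex subset of $L^2(\mathbf P)$, so this set is weakly compact. Its image under $\theta\mapsto\one_D\Dv\theta$ is therefore closed and convex in the Hilbert space of vectors $(w_x)_{x\in\cA}$ which vanish off $D$ and have $w_x$ measurable with respect to $\cF_x$.

If $\one_D(h+\ell)$ is not in the image, there is a separating vector $w$ in this space. The sets $\{w>s\}$ and $\{w<-s\}$ are adapted, so they are admissible in the minimality of $S^-$ and $S^+$. The flow $\operatorname{sign}(w_x-w_y)$ then gives the same contradiction as before.

\medskip\noindent\emph{Lemma~\ref{lem-two-fields}.}
Part (a) uses only submodularity and minimality. The inequality in (b) holds for each value of $\ell$. Since $\{x\in U\}\in\cF_x$, conditioning gives $\Dv\zeta\geq\Dv\theta'-\Dv\theta$ on $U\cap\cA$, and $\Dv\zeta=0$ on $\cA\setminus U$.

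\medskip\noindent\emph{Lemma~\ref{lem-cut}.}
The division into raised and lowered cubes does not depend on $\ell$. Hence $A_B$, $W$, $W'$, $X$ and $X'$ are adapted. By Lemma~\ref{lem-logit}, the sets $S^-\cup X$ and $S^+\setminus X'$ are competitors for the free energies $G^{+,-}$ and $G^{-,+}$. The classification of edges holds for each value of $\ell$. The estimate on $\E\delta_B$ uses only \eqref{eq-derivative}.

\medskip\noindent\emph{Lemma~\ref{lem-increment}.}
We now have
$$\mathcal E(\theta)=\bE\sum_f\theta(f)^2,\qquad\err(\theta)=\bE\sum_{x\in D\cap\cA'}|\Dv\theta(x)-h_x-\ell_x|,$$
with the first sum over free edges meeting $\cA'$. The minimum defining $\Psi_\lambda$ is attained by weak compactness. The minimizer is unique in the same sense as before, and \eqref{eq-budget} holds.

The variables $\ell$ cancel in $(h^B+\ell)-(h+\ell)$, so \eqref{eq-sign} holds with $\Dv$ in place of $\dv$. The summations by parts in Steps 1 and 2 are against the deterministic functions $\chi_B^2$ and $\chi_B$, so \eqref{eq-tower} applies to them. The last estimate of Step 2 persists because conditional expectation is a contraction in $L^1$. Finally, the convexity inequality in Step 3 holds for each value of $\ell$, and the pair $(h,h^B)$ is still exchangeable.

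\medskip
Thus Lemmas~\ref{lem-cut} and~\ref{lem-increment} hold with constants independent of $\beta$. The telescoping argument then proves Proposition~\ref{prop-key}. \qed

\subsection{Proof of Theorem~\ref{thm-main} for $T>0$}

As in Section~\ref{sec-conclusion}, there is a scale $R=2^N\leq\exp(C\epsilon^{-4}\log(1/\epsilon))$ with $M_N\leq m_0$. To conclude we use the disagreement percolation of \cite{Sheffield,AHP}, in its discrete form.

Fix the field. Let $\sigma$ and $\sigma'$ be independent samples in a domain $\Lambda$, with plus and minus boundary conditions respectively. Put $v=(\sigma-\sigma')/2$ and $u=(\sigma+\sigma')/2$. Independently for each edge meeting $\Lambda$, mark it with probability $1-e^{-4\beta}$. Call an edge \emph{open} if it is marked and $v=1$ at both of its endpoints.

We have $\sigma_x\sigma_y+\sigma'_x\sigma'_y=2(u_xu_y+v_xv_y)$, and the field acts only on $u$. Given $u$, the variable $v$ is therefore a zero-field Ising configuration on $\{u=0\}$ at inverse temperature $2\beta$, equal to $1$ on $\Lambda^c$. The Edwards--Sokal coupling for this configuration shows that $p_x^\Lambda$, which is the mean of $v_x$, equals the probability that $x$ is joined to $\Lambda^c$ by open edges.

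Take $\Lambda=\Lambda_L$. An open path from $o$ to $\Lambda_L^c$ yields a sequence of cubes as in Section~\ref{sec-conclusion}. Each selected cube $Q_i$ contains a site joined to $\Lambda(Q_i)^c$ by open edges meeting $\Lambda(Q_i)$. This event is increasing in $\sigma$ and decreasing in $\sigma'$.

Condition on both configurations outside $\bigcup_i\Lambda(Q_i)$. The events for different $i$ become independent. By monotonicity, the probability of each is at most its value when $\sigma$ has plus and $\sigma'$ has minus boundary condition on $\Lambda(Q_i)$. By the previous paragraph and a union bound, that value is at most $\sum_{x\in Q_i}p_x^{\Lambda(Q_i)}$. So \eqref{eq-product} bounds the probability, given the field, that all these events occur. Averaging over the field as before gives $\E p_o^{\Lambda_L}\leq e^{-\lfloor L/(2R)\rfloor}$ for $L\geq CR$. \qed

\end{document}
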